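# A finite calculus for Lagrangian fillings of Legendrian knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Legendrian knot in the standard contact $\mathbf R^3$ can be encoded by two ordered partitions of $\{1,\dots,2k\}$ into pairs. We prove that the knot bounds an oriented Lagrangian surface, not necessarily exact, if and only if the first partition can be turned into the second by moves of two kinds, neither of which changes $k$. Moreover, every such surface is Lagrangian isotopic to one built from these moves (Theorem 1.2). It follows that Lagrangian sliceness is decidable, and that the fillings of any Legendrian knot, of any genus, fall into finitely many Lagrangian isotopy classes. The moves are read off from a foliation by holomorphic discs, after stretching the neck along the filling.

## 1 Introduction

Let $\Lambda$ be a Legendrian knot in $\mathbf R^3$, with the contact form $\alpha=dz-y\,dx$. A *filling* of $\Lambda$ is an oriented, properly embedded Lagrangian surface in the symplectization, without closed components, which is the cylinder over $\Lambda$ at the positive end and is compact otherwise. One may equally well work in the four-ball. As in [Ch], we do not require exactness. If $\Lambda$ is filled by a disc, which is automatically exact, it is called *Lagrangian slice*. Two fillings are *isotopic* if a compactly supported Lagrangian isotopy joins them.

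Fillings are closely tied to one parameter families. A path of Legendrian knots sweeps out a Lagrangian cylinder, so loops act on fillings. The monodromy that Kálmán [K] attached to a loop became the first case of the functoriality of contact homology under exact cobordisms [EHK]. Loops related to his produce infinitely many Hamiltonian isotopy classes of fillings of a single link [CG, CN]. These invariants obstruct and distinguish fillings, but they do not say what an arbitrary filling looks like. For paths of knots, that question is answered by the Reidemeister moves. In this paper we give a complete list of moves for fillings.

### 1.1 Statements of results

A *stack* of size $k$ is an ordered partition $T=(T_1,\dots,T_k)$ of $\{1,\dots,2k\}$ into pairs. Two disjoint pairs are *linked* if exactly one element of the first lies between the elements of the second.

Two stacks $T,T'$ of the same size define a front $\Lambda(T,T')$. Mark the points $(0,j)$, $1\le j\le 2k$, in the $xz$-plane. To their left, place a column of $k$ left cusps, numbered from the top. To their right, place a column of $k$ right cusps, numbered from the bottom. Join the $a$th left cusp to the two points of $T_a$, and the $a$th right cusp to those of $T'_a$, by straight segments, and smooth. Every Legendrian link has such a front (Lemma 2.1).

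Orient the link, and let $e(j)=1$ or $-1$ according as it passes through $(0,j)$ to the right or to the left. In all stacks that we consider, the two elements of each pair have opposite signs.

**Definition 1.1.** A *commutation* exchanges two consecutive unlinked pairs of a stack.

Let $T_a=\{i,p\}$ and $T_b=\{j,q\}$, where $a<b$ and $e(i)=e(j)$. Suppose that no $T_c$ with $a<c<b$ is linked with $\{i,j\}$. Then exchanging $i$ and $j$ is a *swap*. The swap is a *saddle* if

- $i<j$ and neither $p$ nor $q$ lies between $i$ and $j$, or
- $i>j$ and both $p$ and $q$ lie between them.

A *chain* is a sequence of distinct stacks, each obtained from the previous one by a commutation or a saddle.

In section 3 we associate a filling to each chain. Our main result says that there are no others.

**Theorem 1.2.** *Let $\Lambda=\Lambda(T,T')$ be a knot.*

(a) *Each chain from $T$ to $T'$ determines a filling of $\Lambda$, up to isotopy.*

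(b) *Every filling of $\Lambda$ is isotopic to the filling of such a chain.*

*In particular, $\Lambda$ has a filling if and only if there is a chain from $T$ to $T'$.*

The theorem holds for every presentation $(T,T')$ of the knot, and the size never has to be increased. The search is therefore finite.

**Corollary 1.3.** *There is an algorithm that decides, from a front, whether a Legendrian knot has a filling, and whether it is Lagrangian slice. Both problems are in NP.*

Indeed, every filling $L$ satisfies $tb(\Lambda)=-\chi(L)$ [Ch], so the slice knots are the fillable ones with $tb=-1$. A chain contains exactly $tb+k$ saddles (Lemma 2.2), and at most $\binom k2$ commutations are needed between two of them. This gives a certificate of polynomial size.

By [CET], contact $(+1)$-surgery on $\Lambda$ is strongly symplectically fillable exactly when $\Lambda$ is Lagrangian slice. So that property is decidable too.

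**Corollary 1.4.** *The fillings of a Legendrian knot fall into finitely many Lagrangian isotopy classes, hence into finitely many smooth ones. In particular, a finite index subgroup of the fundamental group of the space of Legendrian knots, based at $\Lambda$, fixes every Lagrangian isotopy class of fillings of $\Lambda$.*

**Example 1.5.** Let $e=(+,+,+,-,-,-)$. Then
$$(14,25,36)\to(24,15,36)\to(24,35,16)\to(24,36,15)\to(26,34,15)$$
is a chain of four saddles. It gives a genus one filling of the right-handed trefoil with $tb=1$.

The theorem has three limitations. In positive genus, neither the fillings in (a) nor the isotopies in (b) need be exact, so for exact fillability we obtain only a necessary condition. We do not determine when two chains give the same filling. Non-orientable surfaces are not treated.

Section 2 translates the problem into one about cobordisms between stacks, and section 3 proves (a). Section 4 contains the analysis. In section 5 we extract a chain from a filling, which already gives Corollary 1.3. Section 6 constructs the isotopy in (b).

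### 1.2 Holomorphic foliations

The existence problem has been studied for special families, such as positive knots [HS] and 4-plats [LS], and through obstructions [EHK, CNS]. Fillings have been constructed from pinch moves [EHK], which have a version for grid diagrams [BLW] resembling our saddles. Closed Lagrangians have been built from multi-grid diagrams; see [FW]. For knots with many smoothly distinct fillings, see [CP].

Classification results rest on holomorphic curves. Eliashberg and Polterovich [EP] proved that the unknot has a unique disc filling by straightening a hypersurface foliated by such curves, and we use their idea in section 6. Stretching a pencil of curves along a Lagrangian is the method of Hind [H] and of Dimitroglou Rizell, Goodman and Ivrii [DGI]. Thomson [Th] adapted it to classify the exact fillings of the Hopf link. The use of negative curvature in neck stretching goes back to Viterbo and Eliashberg [EGH]. Our cobordisms are modelled on those of Biran and Cornea [BC], and the shape of Theorem 1.2 is inspired by Dynnikov's monotonic simplification [D].

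Two observations let us handle arbitrary knots and arbitrary genus. First, we use discs whose boundaries can meet the filling at only $2k$ marked points, and at each of them only once. Their degenerations are then described by finite data. Second, an Euler characteristic count forces every swap that occurs to be a saddle. No gluing theorem is needed.

## 2 Preliminaries

### 2.1 Stacks and fronts

A positive braid in which no two strands cross twice is determined, up to Reidemeister III moves, by its permutation. So a column of cusps followed by such a braid, in which the two branches of a cusp do not cross, is half of a front of our type. Any front can be put in plat position by Reidemeister II moves, at the cost of polynomially many crossings.

**Lemma 2.1.** *A plat front with $c$ left cusps and $m$ crossings is Legendrian isotopic to some $\Lambda(T,T')$ of size $c+m$. The stacks can be found in polynomial time.*

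*Proof.* A *jump* is a positive braid in which one strand rises across some consecutive strands and nothing else happens. Consider fronts obtained by inserting $m$ jumps in the middle of some $\Lambda(T,T')$. The plat is one of these. We remove the first jump while raising the size by one.

Apply a Reidemeister I move to the rising strand just before it rises, with the two new cusps below the new crossing. The rising strand now issues from the new left cusp. Pull this cusp down across the strands below it, and then to the bottom of the left column. Each of its branches crosses any other strand at most once, the first jump included. So the left half, together with that jump, comes from a stack.

Pull the new right cusp to the right, as a thin finger crossed only by rising strands. The remaining jumps stay jumps. Finally, pull it down and to the bottom of the right column. $\square$

Define
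$$w(T)=\sum_{a<b}\ \sum_{\substack{i\in T_a,\ j\in T_b\\ i>j}}e(i)e(j).$$

**Lemma 2.2.** *We have $tb(\Lambda(T,T'))=w(T')-w(T)-k$. Commutations preserve $w$. A swap changes $w$ by at most $1$, and raises it exactly when it is a saddle.*

*Proof.* A crossing of the strands $i,j$ has sign $e(i)e(j)$. For $a<b$, the strands $i\in T'_a$ and $j\in T'_b$ cross in the right half when $i>j$. So that half has writhe $w(T')$. In the left half the condition is $i<j$. Since $e$ sums to zero on each pair, the writhe there is $-w(T)$. Subtracting the number of right cusps gives $tb$.

Two unlinked pairs contribute nothing to $w$, in either order. Now consider a swap. A pair before $T_a$ or after $T_b$ makes the same total contribution with $T_a\cup T_b$ as before. The contribution of an intermediate $T_c$ with $T_a$, or with $T_b$, changes up to sign by the sum of $e$ over the elements of $T_c$ between $i$ and $j$. This sum is zero. Finally, let $n$ of the numbers $p,q$ lie between $i$ and $j$. The contribution of $T_a$ with $T_b$ changes by $1-n$ if $i<j$, and by $n-1$ if $i>j$. $\square$

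**Lemma 2.3.** *If $T'$ is obtained from $T$ by any number of commutations, or by one saddle, then $\Lambda(T,T')$ is a standard unlink, that is, a split union of unknots with $tb=-1$.*

*Proof.* At a crossing, the strand of smaller slope is in front. So in each half the arcs are layered from front to back in the order of the stack. Smoothly, the link therefore has an arc presentation with the arcs
$$T_1,\dots,T_k,T'_k,\dots,T'_1$$
on cyclically consecutive pages. On neighbouring pages, unlinked arcs can be exchanged, arcs with one common endpoint can be merged, and arcs with two common endpoints form a split unknot.

In the case of commutations this gives an unlink of $k$ components. For a saddle, first split off the layers outside $[a,b]$. Merge $T_b=\{j,q\}$ and $T'_b=\{i,q\}$ into $\{i,j\}$, and move this arc past the intermediate layers. These now split off as well, and three arcs remain, forming an unknot. So we have an unlink of $k-1$ components.

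In both cases $tb$ is minus the number of components, so each component has $tb=-1$. The components lie in disjoint Darboux balls, and each is standard by [EF]. $\square$

### 2.2 Fillings and cobordisms

We work in $\mathbf R^2_{s\sigma}\times\mathbf R^2_{t\tau}=T^*\mathbf R^2_{st}$, with $\omega=ds\wedge d\sigma+dt\wedge d\tau$. For each pair $\{i,j\}$ fix a U-shaped curve $A(\{i,j\})\subset\mathbf R^2_{t\tau}$. It has one vertical tangent, and its part in $t\ge1$ consists of the rays $\tau=i$ and $\tau=j$. We choose disjoint curves for unlinked pairs.

**Definition 2.4.** A *cobordism* from $T$ to $T'$ is an oriented, properly embedded Lagrangian surface without closed components which, for some $R$ and some functions $c_j$, equals

- $\bigcup_a\{\sigma=a\}\times A(T_a)$ where $s\le -R$,
- $\bigcup_a\{\sigma=a\}\times A(T'_a)$ where $s\ge R$,
- $\bigcup_j\{\sigma=c_j(s)\}\times\{\tau=j\}$ where $t\ge R$,

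and whose remaining part is bounded. The sheet $\tau=j$ is oriented according to $e(j)$. The $c_j$ may vary during an isotopy of cobordisms. A cobordism is *balanced* if $\sigma\,ds+\tau\,dt$ has zero period around each of its ends.

Cobordisms can be concatenated in the $s$ direction. By Stokes' theorem, a cobordism is balanced if each of its components has only one end.

**Proposition 2.5.** *Isotopy classes of balanced cobordisms from $T$ to $T'$ correspond bijectively to isotopy classes of fillings of $\Lambda(T,T')$. Corresponding surfaces are diffeomorphic. Each class has a representative with any prescribed $c_j$ for which the periods vanish.*

*Proof.* Identify the symplectization with $T^*(\mathbf R\times(0,\infty))$, by sending $(x,y,z)$ at level $\theta$ to the covector $\theta y\,dx+z\,d\theta$ at $(x,\theta)$. Let $\Lambda_\theta$ be a Legendrian isotopy, and put $h=\alpha(\partial_\theta\Lambda_\theta)$. Its *trace* is the immersed Lagrangian formed by the covectors $y\,dx+h\,d\theta$. Call the isotopy *expanding* if $h$ is larger at the upper end of each Reeb chord than at the lower end. The trace is then embedded. The cylinder over $\Lambda$ is the trace of $\theta\Lambda$, where scalars act on $y$ and $z$.

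Being expanding is an open and convex condition on $h$, so expanding isotopies can be concatenated and smoothed. Also, for any isotopy on a compact interval, $e^{K\theta}\Lambda_\theta$ is expanding when $K$ is large.

Consider compact Lagrangians over $\mathbf R\times(0,1]$ which near $\theta=1$ are traces of expanding isotopies. Call the germ of that isotopy the *collar*. Suppose we are given such a Lagrangian, a Legendrian isotopy of its boundary, and a collar for the final link. We can append the rescaled trace, then the new collar, and shrink the result back by rescaling the fibres and the $\theta$-axis. This works in compact families, and the choices are contractible; compare [Ch]. Hence the isotopy classes with a fixed collar correspond to the isotopy classes of fillings of the boundary. Paths of collars lift to paths of Lagrangians, compatibly with this correspondence.

Now restrict a balanced cobordism to the region $Q=\{|s|\le R,\ t\le R'\}$ with rounded corners, where $1\ll R\ll R'$. This region is diffeomorphic to $\mathbf R\times(0,1]$. A primitive of $\sigma\,ds+\tau\,dt$ defines a front over $\partial Q$. On the left side, the $a$th cusp is at height $-aR+O(1)$, and for $t\ge1$ the strand $j$ is straight with slope $j$. Along the top, the strands are sorted by $j$. On the right side, the $a$th cusp is at height $aR+O(1)$. So the front is $\Lambda(T,T')$.

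The germ along $\partial Q$ is expanding. A chord on the left or right side joins two layers $a\ne b$, and its length $|a-b|R+O(1)$ grows outward. Along the top and the corners, the height of the strand $j$ above the strand $i<j$ is positive and increases with $t$.

The collars obtained in this way are parametrized by the $c_j$ and the constants of integration, which form a convex set, and by the large numbers $R,R'$. Any Lagrangian over $Q$ with one of these collars extends to a cobordism by the formulas of Definition 2.4. The proposition follows. $\square$

## 3 The filling of a chain

We use the following theorem of Côté and Dimitroglou Rizell [CD], which extends [EP]. Let $\Sigma$ be an open orientable surface of finite type. Then a Lagrangian plane in $T^*\Sigma$ that agrees with a fibre outside a compact set is taken to that fibre by a compactly supported Hamiltonian isotopy.

**Lemma 3.1.** *If $\Lambda(T,T')$ is a standard unlink, there is exactly one isotopy class of cobordisms from $T$ to $T'$ all of whose components are discs.*

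*Proof.* Such cobordisms are balanced. By Proposition 2.5, the number of classes depends only on the Legendrian link. So we may assume that $T=T'$ is the nested stack $T_a=\{a,2k+1-a\}$. We may also assume that our cobordism agrees outside a compact set with the product $\bigcup_a\{\sigma=a\}\times A(T_a)$. The product itself proves existence.

An area preserving diffeomorphism takes the nested curves $A(T_a)$ to parallel lines. The components of the product then become cotangent fibres over $k$ points of a plane. Straighten the first disc by [CD]. The other discs now lie in the cotangent bundle of the punctured plane, where we straighten the second one, and so on. $\square$

*Proof of Theorem 1.2(a).* By Lemmas 2.3 and 3.1, each step of a chain determines a cobordism up to isotopy. Concatenate these. As $\Lambda$ is a knot, the result has one end, so it is balanced. Proposition 2.5 turns it into a filling. $\square$

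## 4 Holomorphic discs

From now on, $\Lambda(T,T')$ is a knot and $L$ is a cobordism from $T$ to $T'$. In this section we foliate a large box by holomorphic discs, and list the ways in which they can break along $L$.

Choose $R$ so that Definition 2.4 holds with $R-2$ in place of $R$. Take a large smooth convex disc $\Delta\subset\{t\le R\}\subset\mathbf R^2_{t\tau}$ whose boundary contains the segment $\{R\}\times[0,2k+1]$. It should contain the projection of $L\cap\{t\le R\}$, and this projection should meet $\partial\Delta$ only on that segment. Put
$$X=[-R,R]\times\mathbf R\times\Delta,\qquad F_s=\{s\}\times\mathbf R\times\partial\Delta .$$
Until section 6 we write $L$ for $L\cap X$, a compact surface with $4k$ corners. The union of the Lagrangian cylinders $F_s$ is the *face* of $X$. Each $F_s$ meets $L$ transversally in the $2k$ *marked points*
$$m_j(s)=(s,c_j(s),R,j),$$
with signs $e(j)$ up to a common factor. Planes parallel to $\mathbf R^2_{s\sigma}$ are *horizontal*, and those parallel to $\mathbf R^2_{t\tau}$ are *vertical*.

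### 4.1 Leaves

A tame almost complex structure $J$, defined near $X$, is *admissible* if

- it is standard for large $|\sigma|$,
- the horizontal planes are complex near the face, and
- the vertical planes are complex near $|s|=R$.

Take coordinates $(r,\rho)$ near $\partial\Delta$, with $\Delta=\{r\le0\}$ and $dt\wedge d\tau=dr\wedge d\rho$. For a holomorphic curve $u$ near the face, $\zeta=(r,\rho)\circ u$ solves $\partial_1\zeta+\mathsf j\,\partial_2\zeta=0$, where $\mathsf j$ is a smooth field of complex structures on $\mathbf R^2$. Eliminating $\rho$ gives an elliptic equation for $r\circ u$ without a zeroth order term. The strong maximum principle and Hopf's lemma give the following.

> **(M)** A connected holomorphic curve in $X$ with boundary on $F_s$ either lies in a horizontal plane in the face, or meets the face only along its boundary. In the second case it does so transversally, and $\rho$ strictly increases along the boundary.

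Likewise, $s\circ u$ obeys the maximum principle near $|s|=R$.

A *leaf over $s$* is an embedded holomorphic disc in $X$, with boundary on $F_s$, that is homotopic to a vertical disc. By (M), its boundary is a graph over $\partial\Delta$. Its *height* is the value of $\sigma$ over a fixed point of $\partial\Delta$.

**Proposition 4.1.** *Let $J$ be admissible. Over each $s$ there is exactly one leaf of each height, and it depends continuously on $s$ and the height. Distinct leaves are disjoint. The leaves over $s$ foliate a smooth hypersurface with boundary $F_s$, and they are vertical for large $|\sigma|$.*

*Proof.* The normal bundle of a leaf has Maslov index zero. By automatic transversality [HLS], the leaf lies in a smooth one parameter family of discs with boundary on $F_s$, whose normal variation vanishes nowhere. By the maximum principle these discs remain in $X$. So the height is a local diffeomorphism on the space of leaves over $s$.

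Where $|\sigma|$ is large, $s+i\sigma$ is holomorphic on a leaf, with constant real part on the boundary. Hence a leaf that reaches this region is vertical.

The area of $\Delta$ is the least positive area of a disc with boundary on $F_s$. So there is no bubbling, and leaves of bounded height subconverge to a holomorphic disc. By (M), the limit is simple, and embedded near its boundary. An interior double point or critical point would prevent the nearby discs from being embedded [MS, Appendix E]. So the limit is a leaf.

Thus the height is a covering map onto $\mathbf R$, and it has one sheet. Compactness and uniqueness give continuity in $s$. Since the normal variation never vanishes, the boundaries of the leaves over $s$ foliate $F_s$. The intersection number of two distinct leaves is therefore locally constant. It is zero when one of them is far away, so they are disjoint by positivity of intersections. $\square$

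### 4.2 Stretching the neck

We need a metric of nonpositive curvature on $L$. Start with the flat plane if $L$ is a disc, and otherwise with a hyperbolic metric on the interior of $L$ that has a funnel end. The end is a warped product. Change the warping function, keeping it convex, so that far out the end is a flat cone of angle $2\pi k$. There it is a $k$-fold cover of the end of the plane, and we cut along the preimage of a large square.

We identify the resulting convex surface with $L$ so that, near each side, the metric is a product for the splitting in Definition 2.4. Geodesic arcs are nondegenerate, of Morse index zero, and unique in their homotopy classes. Closed geodesics are noncontractible and lie in the hyperbolic part. So they too are nondegenerate and of Morse index zero.

Choose a Weinstein neighbourhood $N\subset T^*L$ that is a product near the sides, and in which $F_s$ consists of the cotangent fibres at the marked points. Write $\xi$ for a covector and $N_\delta=\{|\xi|<\delta\}$. Using the Levi-Civita connection, define $J_\varepsilon$ on $N$ by
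$$J_\varepsilon v^{\rm hor}=f_\varepsilon(|\xi|)\,v^{\rm vert}.$$
Here $f_\varepsilon(x)=\varepsilon f(x/\varepsilon)$, where $f$ is positive, constant near $0$, and equal to $x$ for $x\ge1$. Extend $J_\varepsilon$ to an admissible structure, independent of $\varepsilon$ outside $N$. As $\varepsilon\to0$ this stretches the neck along $L$, and $J_\varepsilon$ converges on $X\setminus L$ to a structure $J_0$ with a negative cylindrical end.

Let $\gamma$ be an oriented geodesic. For a covector over $\gamma$, let $\eta$ be its value on the left unit normal. The surfaces $\{\eta=\text{const}\}$ over $\gamma$ are holomorphic for every $\varepsilon$. We write $T^*\gamma$ for the one with $\eta=0$.

Let $u_\nu$ be $J_{\varepsilon_\nu}$-leaves of bounded height over $s_\nu\to s$, where $\varepsilon_\nu\to0$. They all have the same area. By the SFT compactness theorem for curves with cylindrical Lagrangian boundary [BEHWZ, Theorem 10.3 and §11.3], [A], a subsequence converges to a holomorphic building. All curves stay in a compact part of $X$, so it does not matter that the neck has boundary. We call the building a *limit leaf over $s$*.

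Its components in $X\setminus L$ are the *outer components*. The others are grouped into maximal connected subbuildings, the *inner regions*. For small $\delta$ and large $\nu$, an inner region corresponds to a subsurface of $u_\nu$ lying in $\overline N_\delta$. It is bounded by arcs in the marked fibres, and by curves close to lifts $(\gamma,\delta\dot\gamma)$ of geodesics. The rest of $u_\nu$ stays uniformly away from $L$.

**Lemma 4.2.** *A limit leaf has no nodes. The boundaries of its outer components together project injectively to $\partial\Delta$. Each inner region is one of the following:*

- *a sphere with $l\ge2$ holes;*
- *a polygon with $n\ge1$ vertices at marked points and $l$ holes, where $l\ge1$ if $n=1$.*

*No marked point occurs twice as a vertex.*

*Proof.* A node would separate off a part that is closed, or whose boundary has degree zero over $\partial\Delta$. Such a part has zero area. It therefore contains no outer component, and is constant.

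Suppose an outer component lay in a horizontal plane in the face. A puncture of it would give a closed geodesic or a geodesic loop inside one side of $L$, and there are none. So it would be a sphere or a compact disc with boundary on a line, hence constant. By (M), $\rho$ thus strictly increases along all outer boundary arcs. Since $\partial u_\nu$ is a graph over $\partial\Delta$, this gives the injectivity and the last claim.

The restrictions on $l$ hold because no closed geodesic or geodesic loop is contractible. $\square$

The *pattern* of a limit leaf is the collection of the vertex sets of its polygons, regarded as sets of labels. By *index* we mean expected dimension for fixed $s$. Call $s$ *regular* if no limit leaf over $s$ has an outer component of negative index.

**Proposition 4.3.** *For a suitable $J_0$ the following hold.*

(1) *All but countably many $s$ are regular, including $\pm R$. Over a regular $s$, a nonempty pattern is a single pair $\{i,j\}$ with $e(i)\ne e(j)$. The limit leaf then consists of a bigon without holes and two outer discs of index zero, each with one puncture.*

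(2) *For every $s$ there is a set $V$ of at most two labels such that each nonempty pattern over $s$ is one of the following:*

- *a single pair, or the single set $V$;*
- *if $|V|=2$, a single set $V\cup\{p\}$;*
- *if $|V|=2$, two unlinked pairs, one of which is $V$.*

*Proof.* We use the standard dimension formula [CEL, Appendix A]. All geodesics have Morse index zero, so it gives these values.

- An inner sphere with $l$ holes has index $l-2$.
- An inner polygon with $n$ vertices and $l$ holes has index $n-1+l$.
- An outer sphere with $l$ punctures has index $l-2+\mu$. Here $\mu$ is its Maslov index as a surface with boundary on $L$, which is even because $L$ is oriented.
- An outer disc with one boundary puncture and no other puncture has index $\mu-1$. Here $\mu$ is its Maslov index as a bigon between $F_s$ and $L$.

The indices in a limit leaf add up to $1$.

Take $J_0$ so that the vertical planes are complex for $|s|\ge R-1$. The leaves over such $s$ are vertical, and all other leaves lie in $|s|<R-1$. An outer component contained in $|s|\ge R-1$ is a vertical disc, or one of the two halves into which $L$ cuts it. Its index is $1$ or $0$.

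Any other outer component leaves $N$, by Stokes' theorem, and so has points outside $N$ with $|s|<R-1$. If these lie near the face, the component is transverse to the horizontal planes at most of them. At such a point, admissibility does not restrict the variation of $J_0$ along the curve. Components with boundary are simple by Lemma 4.2 and (M). The usual transversality argument [MS, Chapter 3], with $s$ as a parameter, now shows the following for generic $J_0$.

- Simple outer spheres have nonnegative index.
- Outer discs have index at least $-1$.
- Discs of index $-1$ occur over countably many $s$, and there is at most one over each.

For a $d$-fold cover of a sphere with $l_0$ punctures, the Riemann–Hurwitz formula gives $l-2\ge d(l_0-2)$. Hence all outer spheres have nonnegative index. Planes have odd index, so their index is at least $1$. Every closed curve along which the domain breaks surrounds an outer plane.

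Count each polygon together with everything inside its holes. Then it contributes at least $n-1+2l$. So a bigon contributes at least $1$, a monogon or a triangle at least $2$, and any other polygon at least $3$.

Suppose first that the limit leaf has no component of index $-1$, and that its pattern is nonempty. Then it has a single bigon, no planes, and two outer discs of index zero. These discs have $\mu=1$. A bigon of odd Maslov index between oriented Lagrangians joins intersection points of opposite signs. This proves (1).

Now let the limit leaf contain the disc $Z$ of index $-1$ over $s$. Its polygons contribute at most $2$. So there are at most two bigons, or one triangle, or one monogon.

- If $Z$ has no boundary puncture, it covers all of $\partial\Delta$ and the pattern is empty.
- If $Z$ has one boundary puncture, let $V$ be the set of endpoints of that geodesic. When $|V|=1$, the boundary of $Z$ covers the rest of $\partial\Delta$, and the pattern is $V$. When $|V|=2$, the polygon next to $Z$ contains $V$, and the pattern is as claimed.
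- If $Z$ has two boundary punctures, it lies between two bigons whose vertices it determines. Let $V$ be either pair.

Two bigons in the same leaf are disjoint in the domain, so their vertex sets are unlinked. This proves (2). $\square$

## 5 The chain of a filling

We fix $J_0$ as in Proposition 4.3. First we attach a stack to each regular value of $s$. Then we determine how it changes.

### 5.1 Stacks from leaves

Let $u_j(s)$ be the $J_\varepsilon$-leaf through $m_j(s)$, and let $\phi_j(s)$ be its height. These depend continuously on $s$.

Fix $s_*$ and a set $V$ as in Proposition 4.3(2), taking $V$ empty if $s_*$ is regular. Given $\delta$, say that a component of $u^{-1}(N_\delta)$ *meets* the label $j$ if it contains a boundary point mapped to the fibre at $m_j$. Say that the leaf $u$ *joins* two labels if one component meets both. This is an open condition on $u$.

There are $\delta>\delta'>0$ and an interval $I$ around $s_*$ such that, for small $\varepsilon$, every leaf $u$ over $I$ has two properties.

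**(A)** There is a pattern over $s_*$ such that the labels met by each component of $u^{-1}(N_\delta)$ lie in one of its sets.

**(B)** If $\partial u$ passes within $\delta'$ of $m_p$, where $p\notin V$, then $u$ joins $p$ to another label.

Indeed, if (A) failed for a sequence with $\delta,\varepsilon\to0$ and $s\to s_*$, the pattern of a limit leaf would give a contradiction. Fix $\delta$, and suppose that (B) failed for a sequence with $\delta',\varepsilon\to0$ and $s\to s_*$. In a limit leaf, $p$ would be a vertex of a polygon with at least two vertices, which is again a contradiction.

For $p\notin V$, let $\mathcal U_p$ be the set of leaves over $I$ whose boundary passes within $\delta'$ of $m_p$. It is connected, and so is its part over each $s$. By (A) and (B), a leaf in $\mathcal U_p$ either joins $p$ to a single label $q\notin V$ and to nothing else, or joins $p$ to labels in $V$ only. These alternatives are open and mutually exclusive, so the same one holds throughout $\mathcal U_p$. Accordingly, we call $q$ or $V$ the *partner* of $p$.

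Suppose that $s_*$ is regular, and that $q$ is the partner of $p$. Every limit of the leaves $u_p(s_*)$ has pattern $\{p,q\}$. So $u_p(s_*)\in\mathcal U_q$ for small $\varepsilon$, and $p$ is the partner of $q$. All leaves between $u_p(s_*)$ and $u_q(s_*)$ lie in $\mathcal U_q$, so they join $p$ to $q$. By (A), none of them passes through a third marked point.

Hence partners are adjacent when the labels are listed by increasing $\phi_j(s_*)$. This list defines a stack $T(s_*)$, for each small $\varepsilon$. The leaves over $\pm R$ are vertical, so $T(-R)=T$ and $T(R)=T'$.

**Lemma 5.1.** *Let $s_*$ be arbitrary, and let $s_-,s_+\in I$ be regular. For small $\varepsilon$, the stack $T(s_+)$ is obtained from $T(s_-)$ either by commutations, possibly none, or by one swap.*

*Proof.* For small $\varepsilon$, the two labels in each pair of $T(s_\pm)$ are joined, at the scale $\delta$ chosen for $s_*$, by the leaves through their marked points. So the pairs disjoint from $V$ are the pairs of partners, and they are the same in both stacks.

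Let $p,p'\notin V$ be distinct, and suppose that $\phi_p=\phi_{p'}$ somewhere on $I$. One leaf then passes through both marked points. A pattern has at most two labels outside $V$, and if there are two, they form one of its sets. By (A) and (B), $p$ and $p'$ are partners. So labels outside $V$ that belong to different pairs keep their order. If $|V|\le1$, it follows that $T(s_-)=T(s_+)$.

Let $V=\{i,j\}$, and let $\{p,q\}$ be a pair disjoint from $V$. If $\phi_i=\phi_p$ somewhere on $I$, then some leaf joins $p$ to $q$ and passes through $m_i$. By (A), $\{p,q\}$ is not linked with $V$. Thus $i$ can only pass those pairs of partners that are unlinked with $V$.

If no label has partner $V$, then $V$ is a pair in both stacks, and it moves by commutations. Otherwise, exactly two labels have partner $V$. Then the stacks are equal, or they differ by the exchange of $i$ and $j$. In the latter case $i$ passes all the intermediate pairs, so these are unlinked with $V$. Also $e(i)=e(j)$, by Proposition 4.3(1). This is a swap. $\square$

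### 5.2 Every swap is a saddle

Choose regular values $-R=s_0<s_1<\dots<s_M=R$ such that any two consecutive ones lie in a common interval $I$. Pass to a sequence $\varepsilon_\nu\to0$ along which the stacks $T^m=T(s_m)$ are constant. For $0<m<M$ and each pair $T^m_a$, choose one of its labels, and arrange that the leaves through that marked point converge.

The two sides of the bigon in the limit are homotopic geodesics, so they coincide up to orientation. Call this geodesic $\gamma_{m,a}$. It joins the marked points of $T^m_a$. It is transverse to $\partial L$, as otherwise it would run along a side to a corner.

**Lemma 5.2.** *The arcs $\gamma_{m,a}$ are simple and pairwise disjoint.*

*Proof.* Otherwise two distinct lifts $\gamma,\gamma'$ cross in the universal cover $\widetilde L$. They cross exactly once, transversally, and their endpoints are distinct. Lift the corresponding bigons of the approximating leaves to the $\delta$-disc bundle of $\widetilde L$, which is contractible. Their boundaries can be moved to those of $T^*\gamma$ and $T^*\gamma'$ without meeting each other. These two surfaces intersect once, transversally, so the bigons intersect too. But the leaves are embedded and pairwise disjoint. $\square$

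**Proposition 5.3.** *Every swap in the sequence $T^0,\dots,T^M$ is a saddle, and the arcs $\gamma_{m,a}$ cut $L$ into discs.*

*Proof.* Let $S$ be the number of swaps. Cutting $L$ along the $k(M-1)$ arcs gives a surface $L'$ with $\chi(L')=\chi(L)+k(M-1)$.

Each arc joins marked points of opposite signs. Since $L$ is oriented, one side of the arc faces increasing $s$ at both of its ends, and the other side faces decreasing $s$. So the boundary circles of $L'$ correspond to the components of the links $\Lambda(T^{m-1},T^m)$. Such a link has $k-1$ components in the case of a swap, and $k$ otherwise. Thus $L'$ has $kM-S$ boundary circles and no closed components. It follows that $\chi(L')\le kM-S$, with equality only if $L'$ is a union of discs.

Combining this with $tb=-\chi(L)$ and Lemma 2.2, we get
$$S\le k-\chi(L)=k+tb(\Lambda)=w(T')-w(T)\le S .$$
So equality holds throughout. In particular, each swap raises $w$ by $1$. $\square$

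This proves that a fillable knot admits a chain.

## 6 Cutting the filling

It remains to cut $L$ into cobordisms along the arcs just found. We first construct hypersurfaces that meet $L$ in exactly these arcs, and then straighten them.

**Lemma 6.1.** *There is an admissible structure for which, for $0<m<M$, the union $H_m$ of the leaves over $s_m$ meets $L$ transversally in $\bigcup_a\gamma_{m,a}$. These arcs lie in distinct leaves, whose heights increase with $a$.*

*Proof.* Consider the outer components of the limit leaves chosen in section 5.2. They are simple, have distinct images, and are embedded near their boundaries. Their intersections and singular points would be isolated, and would force intersections or singularities of the approximating leaves. For this see [MS, Appendix E], and [Y] for intersections on the boundary. So the components are embedded and pairwise disjoint.

Let $\gamma=\gamma_{m,a}$. In the cylindrical metric, the ends of the two outer components belonging to $\gamma$ converge smoothly to the two halves of $T^*\gamma$. Cut off the difference far down the ends, keeping the boundary in the marked fibres. We obtain a smooth symplectic disc $P=P_{m,a}$, with boundary on $F_{s_m}$, that equals $T^*\gamma$ near $L$. Its tangent planes are as close to complex as we wish, and these discs are pairwise disjoint.

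Each half of $P$ is an embedded bigon of Maslov index $1$. Its tangent bundle accounts for this index, so its normal bundle has index zero. Hence $P$ has a nowhere vanishing normal field that is tangent to $F_{s_m}$ along $\partial P$ and equals $\partial_\eta$ near $L$. Pushing $P$ along this field gives disjoint discs $P^c$, $|c|\le\kappa$, which equal $\{\eta=c\}$ over $\gamma$ near $L$. For small $\kappa$, only $P^0=P$ meets $L$.

Choose a $J_0$-complex complement $E$ to $TP^c$ that is horizontal near the face. Keep $J_0$ on $E$, and give $TP^c$ the complex structure induced from $TX/E$. This is a $C^0$-small change of $J_0$ that vanishes near $L$. Extend it with a cutoff, keeping the horizontal planes complex near the face. We obtain admissible structures $J'_\varepsilon$, equal to $J_\varepsilon$ near $L$, for which all the $P^c_{m,a}$ are leaves.

We claim that for small $\varepsilon$ no other leaf over $s_m$ meets $L$. Otherwise some limit of such leaves has an inner region. The boundaries of the $P^c_{m,a}$ cover neighbourhoods of the marked points, so this region is a sphere with holes. Let $\Omega$ be the corresponding subsurface of an approximating leaf. It is disjoint from every $P$.

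For any of our arcs $\gamma$, the half-hypersurface $\{\eta\ge0\}$ over $\gamma$ is bounded in $N_\delta$ by $T^*\gamma\subset P$. So it has intersection number zero with $\partial\Omega$. The closed geodesics bounding $\Omega$ contribute one intersection for each crossing of $\gamma$ from right to left, and all of these have the same sign. So there are no such crossings. The same argument with $\{\eta\le0\}$ excludes crossings in the other direction. By Proposition 5.3 these closed geodesics lie in discs, which is impossible. $\square$

We now return to the noncompact cobordism $L\subset\mathbf R^4$.

**Lemma 6.2.** *After a compactly supported Hamiltonian isotopy, $L$ meets each hyperplane $\{s=s_m\}$, $0<m<M$, transversally in $k$ curves. The $a$th curve projects to an embedded curve in $\mathbf R^2_{t\tau}$ with the same ends as $A(T^m_a)$. Where two of the projections meet, the curve with larger $a$ has larger $\sigma$.*

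*Proof.* The leaves are symplectic, so their height $\phi$ strictly increases along the characteristics of $H_m$. Extend $\phi$ to a neighbourhood of $H_m$ so that it is constant on $L$ near each arc.

*Step 1: the face.* Near the face, $H_m$ is a graph $s=s_m+h(r,\rho,\sigma)$, where $h=0$ for $r=0$ and for large $|\sigma|$. Multiply $h$ by a cutoff $\beta(r)$ that vanishes near $r=0$, equals $1$ outside a thin collar, and has $|r\beta'|$ small.

The new tangent hyperplanes are close to $\{ds=\lambda\,dr\}$, with $\lambda$ between $0$ and $\partial_rh$. Such a hyperplane has characteristic direction $\partial_\sigma-\lambda\partial_\rho$. Along $F_{s_m}$, the derivative of $\phi$ in this direction is positive for $\lambda=0$ and for $\lambda=\partial_rh$, hence also in between. So $\phi$ still increases along the characteristics. The modified $H_m$ meets $L$ transversally in $k$ arcs, lying in level sets of $\phi$ in the same order as before. Extend it by $\{s=s_m\}$ outside $X$.

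*Step 2: the holonomy.* Now $H_m$ agrees with a hyperplane outside a compact set, and no characteristic is trapped in a compact set. So each characteristic runs from $\sigma=-\infty$ to $\sigma=+\infty$. The holonomy is a compactly supported area preserving map of the plane, and is therefore Hamiltonian. We cancel it by inserting, high above $L$, a graph $s=s_m+\kappa G(t,\tau,\kappa\sigma)$, with a suitable compactly supported $G$ and small $\kappa$.

Following the characteristics gives a diffeomorphism $\{s=s_m\}\to H_m$ that preserves $\omega$. After reparametrizing the characteristics, it is the identity outside a compact set. By the coisotropic neighbourhood theorem, it extends to a symplectomorphism of neighbourhoods with the same property.

*Step 3: the complement.* We use two theorems of Gromov [G]; see [MS, Theorems 9.4.2 and 9.5.2].

- If a connected exact symplectic four-manifold is identified with $\mathbf R^4$ outside compact sets, then the identification extends to a symplectomorphism, after enlarging those sets.
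- The group of compactly supported symplectomorphisms of $\mathbf R^4$ is connected.

Each region between the hyperplanes, and each of the two outer half-spaces, is symplectomorphic to $\mathbf R^4$. Step 2 identifies it, outside a compact subset, with the corresponding component of the complement of the $H_m$. Hence a compactly supported Hamiltonian isotopy takes every $H_m$ to $\{s=s_m\}$.

The characteristics become the lines parallel to the $\sigma$-axis. Each curve meets a characteristic at most once, and different curves meet it in the order of their values of $\phi$. The projections are immersed because $L$ is Lagrangian and transverse to the hyperplane. $\square$

*Proof of Theorem 1.2(b).* Represent the filling by a cobordism $L$ as in Lemma 6.2. The conclusions of that lemma persist for $s$ near $s_m$, where $L$ consists of $k$ sheets.

Let $b(s)\ge0$ be a bump function supported in this range and equal to $1$ near $s_m$. Add $Ka\,b(s)$ to the coordinate $\sigma$ on the $a$th sheet, and let $K$ grow from $0$. By the last assertion of Lemma 6.2, the sheets stay disjoint. So this is an isotopy of cobordisms.

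A sheet is determined by a path of embedded curves in $\mathbf R^2_{t\tau}$, together with one function of $s$. Indeed, $\sigma$ generates the motion of the curve, and is determined by that motion up to a function of $s$. So we can deform the $a$th sheet, inside the region where $b=1$, until near $s_m$ it is the product of a level of $\sigma$ with $A(T^m_a)$. This deformation changes $\sigma$ by an amount that does not depend on $K$. For large $K$ the sheets therefore stay disjoint. Finally, move the levels to $\sigma=a$ near $s_m$, keeping their order.

Now $L$ is a concatenation of cobordisms from $T^{m-1}$ to $T^m$. By Proposition 5.3, each of them is a union of discs, and its two stacks differ by commutations or by one saddle. By Lemmas 2.3 and 3.1, it is isotopic to the cobordism associated with these moves in section 3.

If a stack occurs twice in the resulting sequence, only commutations take place in between, because saddles raise $w$. That part is isotopic to a product by Lemma 3.1, and we delete it. What remains is a chain.

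Since $\Lambda$ is a knot, all cobordisms that occurred during the isotopy of $L$ are balanced. Proposition 2.5 completes the proof. $\square$
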